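# Heilbronn's triangle problem: the bound Δ(n) = O(n^{-7/6})

Claude

*Autonomous unpublished manuscript*

## 1. Known and new results

Let $\Delta(n)$ be the least number such that any $n$ points of $[0,1]^2$ contain three spanning a triangle of area at most $\Delta(n)$. After work of Roth and Schmidt, Komlós, Pintz and Szemerédi proved $\Delta(n)\le n^{-8/7+o(1)}$. The source paper [1] improved this to $n^{-8/7-1/2000}$. The best bound I know of is the later theorem of Cohen, Pohoata and Zakharov [2]:
$$\Delta(n)\le n^{-7/6+o(1)}.$$
We remove the factor $n^{o(1)}$ completely.

**Theorem 1.** *There is an absolute constant $C$ such that $\Delta(n)\le Cn^{-7/6}$ for all $n\ge3$.*

The gain over [2] is subpolynomial: I do not improve the exponent $7/6$, which [1] identifies as the limit of the high–low method. To my knowledge, Theorem 1 is new even for homogeneous sets.

It rests on two incidence theorems.

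**Theorem 2.** *Let $0<\delta\le1$ and $p_1,\dots,p_n\in[0,1]^2$. Let $\ell_i$ be a line through $p_i$, and suppose that $\operatorname{dist}(p_j,\ell_i)\ge\delta$ whenever $i\ne j$. Then*
$$n\le C\delta^{-3/2}\log(2/\delta).$$

**Theorem 3.** *If in addition $|p_i-p_j|\ge r>0$ whenever $i\neq j$, then*
$$n\le C\delta^{-3/2}\log^{18}\Big(2+\frac1{nr^2}\Big).$$

The previous bound in both settings was $n\le\delta^{-3/2-o(1)}$ [2]. Theorem 3 loses only a constant when $r$ is comparable to $n^{-1/2}$.

**Method and credit.** The new tool is an explicit positive definite kernel on point–line pairs that is nonpositive unless there is a near-incidence. We use it in the manner of Delsarte's method. It was suggested by the positivity of the operators $|p|^a|q|^b+|q|^b|p|^a$, studied by Lieb and by Chen and Siedentop.

The reduction to point–line pairs, their anisotropic rescaling, and the passage to an extremal configuration come from [2]. Lemma 7 is a version of the high–low inequality of Roth, Guth–Solomon–Wang and [1], proved in the style of the Bombieri–Iwaniec double large sieve. Attributions beyond the source are from memory. No result from these works is assumed.

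Throughout, $\lesssim$, $\asymp$ and $O(\cdot)$ hide only absolute constants.

**Proof of Theorem 1 from Theorem 3.** Take $n\ge4$ points whose triangles all have area at least $\Delta>0$. Remove a closest remaining pair $\lfloor n/4\rfloor$ times. By packing, each removed pair has length at most some $R\asymp n^{-1/2}$.

For some integer $s\ge1$, at least $2^{-s}\lfloor n/4\rfloor$ of these pairs have length in $(r,2r]$, where $r=2^{-s}R$. Their endpoints are pairwise more than $r$ apart, since all were present when the first such pair was removed.

For each such pair, take one endpoint and the line through the pair. Every point outside the pair is at distance at least $\Delta/r$ from this line. In particular $\Delta/r\le\sqrt2$. Theorem 3 with $\delta=\Delta/(2r)$ gives
$$2^{-s}n\lesssim \big(2^{-s}n^{-1/2}/\Delta\big)^{3/2}s^{18}.$$
Hence $\Delta^{3/2}\lesssim 2^{-s/2}s^{18}n^{-7/4}\lesssim n^{-7/4}$. ∎

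## 2. Flags

A *flag* is a pair $\omega=(x,\ell)$, where $x\in\mathbb R$ and $\ell(z)=mz+c$ is an affine function. Its *marked point* is $(x,y)=(x,\ell(x))$. For an ordered pair $\omega,\omega'$ put
$$a=x'-x,\qquad b=m'-m,\qquad d=(\ell'-\ell)(x'),\qquad d^*=(\ell'-\ell)(x).$$
Then $d=y'-y-ma$ and $d-d^*=ab$. The numbers $|d|$ and $|d^*|$ are the vertical distances from each marked point to the other line. Swapping the flags swaps them.

Define the *boxes*
$$B(\omega;u,v)=\{\omega':|a|\le u,\ |b|\le v,\ |d|\le 2uv\}.$$
Let $o$ be the flag with $x=0$ and $\ell=0$, and let
$$\Omega=B(o;\tfrac18,\tfrac18)=\{|x|\le\tfrac18,\ |m|\le\tfrac18,\ |y|\le\tfrac1{32}\}.$$

**Rescaling.** For a flag $\omega_0=(x_0,\ell_0)$, the affine map
$$(z,y)\mapsto\Big(\frac{z-x_0}{u},\frac{y-\ell_0(z)}{uv}\Big)$$
acts on flags and divides $a,b,d$ by $u,v,uv$ respectively. It maps $B(\omega_0;u/8,v/8)$ onto $\Omega$. By rescaling and compactness, each $B(\omega;u,v)$ is covered by $O(1)$ boxes $B(\,\cdot\,;u/8,v/8)$.

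Call $X\subset\Omega$ *$\delta$-free* if $|d|\ge\delta$ for all ordered pairs of distinct members. Call it *$r$-spaced* if $\max(|a|,|d|)\ge r$ for all such pairs.

In Theorems 2 and 3, after possibly swapping the axes, at least half of the lines have slope in $[-1,1]$. Keep those, and apply $(x,y)\mapsto(x/8,y/64)$. The result is a $(\delta/64)$-free subset of $\Omega$, which in Theorem 3 is also $(r/192)$-spaced. So it suffices to prove the following for a $\delta$-free $X\subset\Omega$ with $|X|=n\geq 1$ and $\delta\le1$:
$$n\lesssim\delta^{-3/2}\log(2/\delta),\tag{1}$$
$$n\lesssim\delta^{-3/2}\log^{18}\big(2+1/(nr^2)\big)\quad\text{if $X$ is $r$-spaced}.\tag{2}$$

**A random flag.** Given such an $X$, choose a uniformly random member, called the *parent*. Apply to it the map $(z,y)\mapsto(z+\xi,y+\eta z)$, where $\xi,\eta$ are independent and uniform in $[-\delta/10,\delta/10]$. Let $\nu$ be the law of the resulting flag. For fixed $\xi,\eta$, this map preserves $a,b,d$.

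From now on, $\mathbb P$ and $\mathbb E$ refer to two independent flags $\omega,\omega'$ of law $\nu$. Almost surely,
$$|x|,|m|\le\tfrac14,\qquad |y|\le\tfrac1{16},\qquad 0<|a|,|b|\le\tfrac12,\qquad |d|\le1.\tag{3}$$
The two perturbations change $d=y'-y-ma$ by at most $\delta/10$. Therefore
$$|d|,|d^*|\ge\delta/2\quad\text{unless the parents coincide, which has probability }1/n.\tag{4}$$

## 3. The kernel, and the proof of Theorem 2

Let $0\le\tau\le\frac14$ and $\sigma=\frac12+\tau$. All implied constants are uniform in $\tau$.

**Lemma 4.** *Let $\alpha\ne\beta$ be nonzero reals and $f(s)=|s-\alpha|^{-\sigma}|s-\beta|^{-\sigma}$. Let $V$ be the set of $s$ for which both $\alpha$ and $\beta$ lie between $0$ and $s$. Then*
$$\int_{\mathbb R}\big(f(s)-f(0)\big)|s|^{\sigma-2}\,ds=4\sin^2\frac{\pi\sigma}2\int_Vf(s)|s|^{\sigma-2}\,ds.$$

*Proof.* Using principal branches, put $g(s)=(1-s/\alpha)^{-\sigma}(1-s/\beta)^{-\sigma}$. The function $(g(s)-1)(-is)^{\sigma-2}$ is holomorphic in the upper half-plane. Its singularities at $0,\alpha,\beta$ have order less than $1$, and it is $O(|s|^{\sigma-2})$ at infinity. By Cauchy's theorem, its boundary values have integral zero over $\mathbb R$.

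For real $s$, let $q(s)\in\{0,1,2\}$ count how many of $\alpha,\beta$ lie between $0$ and $s$. With $\pm$ the sign of $s$, the boundary values are
$$g(s)=\frac{f(s)}{f(0)}e^{\pm i\pi\sigma q(s)},\qquad(-is)^{\sigma-2}=-|s|^{\sigma-2}e^{\mp i\pi\sigma/2}.$$
Taking real parts gives
$$\int\Big(f(s)\cos\big(\pi\sigma(q(s)-\tfrac12)\big)-f(0)\cos\tfrac{\pi\sigma}2\Big)|s|^{\sigma-2}ds=0.$$
Off $V$, the first cosine equals $\cos\frac{\pi\sigma}2$. On $V$, it equals $\cos\frac{3\pi\sigma}2=(1-4\sin^2\frac{\pi\sigma}2)\cos\frac{\pi\sigma}2$. Divide by $\cos\frac{\pi\sigma}2$. ∎

Fix a smooth even $\varphi\ge0$ supported in $[-\frac14,\frac14]$, with integral $1$. For $0<w\le1$ let $\varphi_w=w^{-1}\varphi(\cdot/w)$ and $\Phi=\varphi_w*\varphi_w$. On real functions in $C_c^\infty(\mathbb R)$, consider the inner product
$$[f,g]=\frac12\iint\big(f(t)-f(t')\big)\big(g(t)-g(t')\big)|t-t'|^{\sigma-2}\,dt\,dt'.$$
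Put
$$G(s)=[\varphi_w,\varphi_w(\cdot-s)]=\int\big(\Phi(s)-\Phi(s+h)\big)|h|^{\sigma-2}dh.$$
The last formula and scaling show that
$$|G(s)|\lesssim(w+|s|)^{\sigma-2},\qquad G(s)\le0\ \text{ for }|s|\ge w/2.\tag{5}$$
For pairs of flags with $ab\ne0$, define the symmetric kernel
$$K(\omega,\omega')=\int_{\mathbb R}|z-x|^{-\sigma}|z-x'|^{-\sigma}\,G\big(\ell'(z)-\ell(z)\big)\,dz.$$

**Lemma 5.**

(a) *If $|d|,|d^*|\ge w$, then $K\le0$. If moreover $dd^*>0$, then*
$$-K\gtrsim|a|^{-2\tau}\max(|d|,|d^*|)^{\tau-3/2}.$$

(b) *If $\tau>0$ and $\min(|d|,|d^*|)<w$, then*
$$K\lesssim\tau^{-1}w^{-1}|a|^{-2\tau}(|ab|+w)^{\tau-1/2}.$$

*Proof.* Substituting $s=\ell'(z)-\ell(z)$ gives
$$K=|b|^{2\tau}\int fG,\qquad f(s)=|s-d|^{-\sigma}|s-d^*|^{-\sigma}.$$

(a) The function $f$ is locally integrable, bounded at infinity, and smooth near $\operatorname{supp}\Phi\subset[-w/2,w/2]$. Fubini's theorem therefore gives
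$$-\int fG=\int\Phi(t)\int\big(f(t+h)-f(t)\big)|h|^{\sigma-2}\,dh\,dt.$$
The inner integral is nonnegative by Lemma 4, applied with $\alpha=d-t$ and $\beta=d^*-t$.

If $dd^*>0$, then $\alpha,\beta$ have the same sign. So $V$ contains the interval of length $|\alpha-\beta|=|ab|$ just beyond the farther of them. On this interval, $f(t+h)\gtrsim|ab|^{-2\sigma}$ and $|h|\le3\max(|d|,|d^*|)$. The inner integral is thus $\gtrsim|ab|^{-2\tau}\max(|d|,|d^*|)^{\sigma-2}$, as required.

(b) By (5), $K\lesssim|b|^{2\tau}w^{\sigma-2}\int_{-w/2}^{w/2}f$. If $|ab|\le4w$, use $\int_{\mathbb R}f\lesssim\tau^{-1}|ab|^{-2\tau}$. If $|ab|>4w$, one of $d,d^*$ is at distance at least $|ab|/2$ from $[-w/2,w/2]$, so $\int_{-w/2}^{w/2}f\lesssim|ab|^{-\sigma}w^{1-\sigma}$. Both cases give the claim. ∎

**Lemma 6.** *Conditionally on any two parents,*
$$\mathbb E|K|\lesssim w^{\sigma-2}\int_{-2}^2(|q|+\delta)^{-2\sigma}dq+\delta^{-1}w^{\sigma-1}.\tag{6}$$
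*Unconditionally, $\mathbb EK\gtrsim1$.*

*Proof.* We prove (6) with $|G|$ in place of $G$ in the definition of $K$. This also justifies the use of Fubini's theorem below.

If the parent of $\omega$ has abscissa $x_0$, then $\mathbb E|z-x|^{-\sigma}\lesssim(|z-x_0|+\delta)^{-\sigma}$. Independence, (5) and Cauchy–Schwarz bound the contribution of $|z|\le1$ by the first term of (6).

For $|z|>1$, the product of the two weights is $O(1/|z|)$. The random shear gives $\ell'(z)$ a density bounded by $O(1/(\delta|z|))$. Hence $\mathbb E|G(\ell'(z)-\ell(z))|\lesssim w^{\sigma-1}/(\delta|z|)$. Integrating in $z$ gives the second term.

Now let $F_z(t)=\mathbb E\big[|z-x|^{-\sigma}\varphi_w(t-\ell(z))\big]$. By bilinearity,
$$\mathbb EK=\int_{\mathbb R}[F_z,F_z]\,dz,$$
and the integrand is nonnegative. For $|z|\le1$, (3) shows that $F_z$ is supported in $[-2,2]$ and that $\int F_z\gtrsim1$. Keeping only $t\in[-2,2]$ and $t'\in[3,4]$ in the inner product gives $[F_z,F_z]\gtrsim\int F_z^2\gtrsim1$. ∎

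**Proof of Theorem 2.** Take $\tau=0$ and $w=\delta/2$. By (4) and Lemma 5(a), $K\le0$ unless the parents coincide. Lemma 6 gives
$$1\lesssim\mathbb EK\lesssim n^{-1}\delta^{-3/2}\log(2/\delta).$$
This is (1). ∎

## 4. Incidences and energies

Fix a smooth $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$, and let $\Lambda(t)=\max(1-|t|,0)$. Define
$$N(u,v,w)=\mathbb P(|a|\le u,\ |b|\le v,\ |d|\le w),\qquad e(u,v)=\frac{N(u,v,2uv)}{(uv)^{3/2}},$$
$$I(u,v,w)=\frac{\mathbb E\big[\Lambda(a/u)\Lambda(b/v)\chi(d/w)\big]}{w\sqrt{uv}}.$$
The energy $e$ measures concentration in boxes, and $I$ is a local incidence count.

**Lemma 7 (high–low).** *For $0<w\le uv$,*
$$|I(u,v,w)-I(u,v,w/2)|\lesssim\sqrt{e(w/v,v)\,e(u,w/u)}.$$

*Proof.* We prove this for every compactly supported probability measure on flags. Both sides transform in the same way under rescaling, so assume $u=v=1$.

Partition the $(x,m)$-plane by a uniformly shifted unit grid. Two flags share a cell with probability $\Lambda(a)\Lambda(b)$. Let $\nu_0$ be the restriction of the measure to one cell, and define $N_0$ like $N$, using $\nu_0\times\nu_0$. Put $\psi(t)=\chi(t)-2\chi(2t)$. By Cauchy–Schwarz over the cells, it suffices to prove
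$$\Big|\iint w^{-1}\psi(d/w)\,d\nu_0\,d\nu_0\Big|\lesssim w^{-3/2}\sqrt{N_0(w,1,2w)\,N_0(1,w,2w)}.\tag{7}$$
After a translation and a shear, we may assume $x,m\in[0,1]$ on the cell.

Let $f_\lambda$ be the $x$-marginal of $e^{i\lambda y}\nu_0$, and $g_\lambda$ the $m$-marginal of $e^{-i\lambda c}\nu_0$. Since $d=y'-mx'-c$, the integral in (7) equals
$$\frac1{2\pi}\int\hat\psi(w\lambda)\Sigma_\lambda\,d\lambda,\qquad\Sigma_\lambda=\iint\chi(x)\chi(m)e^{-i\lambda mx}\,df_\lambda(x)\,dg_\lambda(m).$$

Let $\rho(t)=w^{-1}e^{-t/w}1_{t>0}$. Then $f_\lambda=(1+w\partial)(f_\lambda*\rho)$ as distributions, and likewise for $g_\lambda$. The function
$$(1-w\partial_x)(1-w\partial_m)\big[\chi(x)\chi(m)e^{-i\lambda mx}\big]$$
is a sum of $O(1)$ terms $h_1(x)h_2(m)e^{-i\lambda mx}$ with $\|h_1\|_\infty\|h_2\|_\infty\lesssim1+w^2\lambda^2$. Integration by parts and Plancherel's theorem give
$$|\Sigma_\lambda|\lesssim(1+w^2\lambda^2)\,|\lambda|^{-1/2}\,\|f_\lambda*\rho\|_2\,\|g_\lambda*\rho\|_2 .$$
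Since $\int\psi=0$, we have $|\hat\psi(\zeta)|\lesssim|\zeta|^{1/2}(1+\zeta^2)^{-2}$. The left side of (7) is therefore
$$\lesssim w^{1/2}\int\frac{\|f_\lambda*\rho\|_2\|g_\lambda*\rho\|_2}{1+w^2\lambda^2}\,d\lambda.$$

With $Q$ ranging over a grid of $w\times w$ squares,
$$\int\frac{\|f_\lambda*\rho\|_2^2}{1+w^2\lambda^2}d\lambda=\frac{\pi}{2w^2}\iint e^{-(|x-x'|+|y-y'|)/w}d\nu_0\,d\nu_0\lesssim w^{-2}\sum_Q\nu_0\{(x,y)\in Q\}^2.$$
The last sum is at most $N_0(w,1,2w)$, because $d=y'-y-ma$. The same computation for $g_\lambda$, in the $(m,c)$-plane, yields $N_0(1,w,2w)$, because $d=bx'+c'-c$. Cauchy–Schwarz in $\lambda$ now proves (7). ∎

**Lemma 8.** *There is an absolute $C_0$ such that $N(u,v,2uv)\le C_0D\,N(u,v/D,2uv)$ for every integer $D\ge1$.*

*Proof.* Partition the flags into cells $\{x\in U,\ m\in V,\ \ell(x_U)\in W\}$. Here $U,V,W$ are grid intervals of lengths $u,v,uv$, and $x_U$ is the left endpoint of $U$.

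Call two cells adjacent if they contain, in either order, a pair counted by $N(u,v,2uv)$. All lines in a given cell and in the cells adjacent to it agree to within $O(uv)$ on the tripled interval $3U$. So each cell is adjacent to $O(1)$ cells, and
$$N(u,v,2uv)\lesssim\sum_{\text{cells }R}\nu(R)^2.$$
Split each cell into $D$ parts $R'$ by dividing $V$ equally. Then $\sum\nu(R)^2\le D\sum\nu(R')^2$. Two flags in the same part satisfy $|a|\le u$, $|b|\le v/D$ and $|d|\le2uv$. ∎

For integers $j,k,t\ge0$, write
$$e_{j,k}=e(2^{-j},2^{-k}),\qquad I_{j,k}(t)=I(2^{-j},2^{-k},2^{-t}),$$
$$\tilde e_{j,k}=2^{\tau(j-k)}e_{j,k},\qquad\tilde I_{j,k}(t)=2^{\tau(j-k)}I_{j,k}(t),\qquad S_t=\sum_{j+k\le t}\tilde e_{j,k}.$$
The sequence $S_t$ is nondecreasing, and $S_0=1$ by (3). The weights are compatible with Lemma 7: for $t\ge j+k$,
$$|\tilde I_{j,k}(t)-\tilde I_{j,k}(t+1)|\lesssim2^{\tau(j-k)}\sqrt{e_{t-k,k}\,e_{j,t-j}}=\sqrt{\tilde e_{t-k,k}\,\tilde e_{j,t-j}}.\tag{8}$$

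The next proposition uses the strict negativity in Lemma 5(a) to produce incidences at scales where $S_t$ grows slowly.

**Proposition 9.** *There are absolute constants $C$ and $\kappa\in\mathbb N$ such that, for $0<\tau\le\frac14$ and every integer $M\ge\kappa$,*
$$S_{M-\kappa}\le\tfrac12S_M+C\tau^{-2}\Big(R_M+\sum_{j+k\le M}\tilde I_{j,k}(M)\Big).$$
*Here $R_M=w^{\tau-3/2}\,\mathbb E\big[|a|^{-2\tau}1_{|a|\le w,\,|d|\le w}\big]$ and $w=2^{-M}$.*

*Proof.* Choose $D=2^\kappa$ with $C_0D^{-1/4}\le\frac12$. Let $u=2^{-j}$ and $v=2^{-k}$, with $j+k\le M-\kappa$. Since $\tilde e_{j,k}=u^{-2\tau}(uv)^{\tau-3/2}N(u,v,2uv)$, Lemma 8 gives
$$\tilde e_{j,k}\le C_0D^{\tau-1/2}\,\tilde e_{j,k+\kappa}+C_0D\,u^{-2\tau}(uv)^{\tau-3/2}\,\mathbb P(\mathcal E_{j,k}),$$
where
$$\mathcal E_{j,k}=\{|a|\le u,\ |b|\le v/D,\ 2uv/D<|d|\le2uv\}.$$

On $\mathcal E_{j,k}$ we have $|d|>2w$ and $|d-d^*|=|ab|<|d|/2$. Lemma 5(a) therefore gives $-K\gtrsim|a|^{-2\tau}|d|^{\tau-3/2}$ there.

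Fix a pair of flags. Among the events $\mathcal E_{j,k}$ containing it, the product $uv$ takes $O(1)$ values, all comparable to $|d|$. Also, the sum of $u^{-2\tau}$ over dyadic $u\ge|a|$ is $O(\tau^{-1}|a|^{-2\tau})$. Writing $K^\pm$ for the positive and negative parts of $K$ and summing over $j,k$, we get
$$S_{M-\kappa}\le\tfrac12S_M+O(\tau^{-1}\mathbb EK^-).$$

By Lemma 6, $\mathbb EK^-\le\mathbb EK^+$. By Lemma 5 and the symmetry between $|d|$ and $|d^*|$,
$$\mathbb EK^+\lesssim\tau^{-1}\,\mathbb E\big[w^{-1}|a|^{-2\tau}(|ab|+w)^{\tau-1/2}1_{|d|\le w}\big].$$
Pairs with $|a|\le w$ contribute at most $R_M$ to the last expectation.

For any other pair, let $u$ be the least power of two with $u\geq 2|a|$. Let $v$ be the least power of two with $v\geq\max(2|b|,w/u)$. By (3), $u,v\le1$. Moreover $u\asymp|a|$ and $w\le uv\lesssim|ab|+w$. So the integrand is
$$\lesssim w^{-1}u^{-2\tau}(uv)^{\tau-1/2}\Lambda(a/u)\Lambda(b/v)\chi(d/w).$$
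This is the integrand of some $\tilde I_{j,k}(M)$ with $j+k\le M$. ∎

## 5. Proof of Theorem 3

We prove (2). Fix $r$, and put
$$\mathcal L(n)=L_0+\max\big(0,\log_2(1/(nr^2))\big),$$
where $L_0$ is a sufficiently large absolute constant. The implied constants in Steps 1–4 do not depend on $L_0$.

The marked points of an $r$-spaced subset of $\Omega$ are $r/2$-separated, so its size is bounded in terms of $r$. Hence
$$\Theta=\sup\frac{|X|\,\delta^{3/2}}{\mathcal L(|X|)^{18}}$$
is finite, where the supremum is over $0<\delta\le1$ and nonempty $\delta$-free, $r$-spaced $X\subset\Omega$. We must bound $\Theta$ independently of $r$.

Choose $(X,\delta)$ whose ratio is at least $\Theta/2$, and set
$$n=|X|,\qquad A=n\delta^{3/2},\qquad L=\lceil\mathcal L(n)\rceil,\qquad\tau=1/L.$$
It suffices to show that $A\lesssim L^{18}$.

Let $T$ be the integer with $\delta/8<2^{-T}\le\delta/4$. By (1), $A\lesssim T$. So we may assume
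$$A\ge1,\qquad T\ge L^9.$$

### Step 1. Energy bounds

Let $u=2^{-j}$ and $v=2^{-k}$ with $j+k\le T$. Suppose a box $B(\omega;u/8,v/8)$ contains $n'$ members of $X$. They rescale to an $r$-spaced, $\delta'$-free subset of $\Omega$, where $\delta'=\delta/(8uv)\le1$.

If $n'\ge n(uv)^{3/2}$, then $\mathcal L(n')/\mathcal L(n)\le1+\frac32(j+k)$, and the choice of $X$ gives
$$n'\delta'^{3/2}\le\Theta\,\mathcal L(n')^{18}\lesssim A(1+j+k)^{18}.$$
So in all cases $n'/n\lesssim(uv)^{3/2}(1+j+k)^{18}$. Applying (1) to the rescaled set instead gives $n'/n\lesssim(uv)^{3/2}A^{-1}(1+T-j-k)$.

By covering, the same bounds hold for the boxes $B(\omega;u,v)$. They pass to $\nu$, because the perturbing maps send boxes to boxes with the same parameters. Thus, for $j+k\le T$,
$$e_{j,k}\lesssim(1+j+k)^{18},\tag{9}$$
$$e_{j,k}\lesssim A^{-1}(1+T-j-k).\tag{10}$$

Next we use the spacing. Fix $\omega$ and the perturbing map of $\omega'$. The conditions $|a|\le u$ and $|d|\le w$ confine the marked point of the parent of $\omega'$ to a parallelogram of horizontal extent $2u$, vertical thickness $2w$ and slope at most $1$ in absolute value. By packing,
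$$N(u,v,w)\lesssim n^{-1}(1+u/r)(1+w/r).$$
We have $1/(nr^2)\le2^L$ and $n\gtrsim2^{3T/2}$, so $1/(nr)\lesssim2^{L/2-3T/4}\le2^{-2T/3}$. Therefore
$$N(u,v,w)\lesssim n^{-1}+2^{-2T/3}(u+w)+2^Luw.\tag{11}$$
In particular,
$$N(u,v,w)\lesssim2^Luw\qquad\text{if }u,w\ge2^{-T/2}.\tag{12}$$

For $j+k\le T/2$, (12) gives $e_{j,k}\lesssim2^{L-(j-k)/2}$. When $j>k$, take the geometric mean of this bound and (9), with weights $4/L$ and $1-4/L$. When $j\le k$, use (9) alone. We obtain
$$\tilde e_{j,k}\lesssim(1+j+k)^{18}\,2^{-|j-k|/L}\qquad(j+k\le T/2).\tag{13}$$

### Step 2. A scale of slow growth

By (13), $S_{2L^8}\le L^{O(1)}$. On the other hand, $S_0=1$ and $(1+L^{-5})^{L^6}\ge2^L$. Since $L$ is large, some $1\le i\le L^6$ satisfies
$$S_{2iL^2}\le(1+L^{-5})S_{2(i-1)L^2}.$$
Put $M=(2i-1)L^2$. Then
$$L^2\le M\le2L^8-L^2,\qquad S_{M+L^2}-S_{M-L^2}\le L^{-5}S_M.\tag{14}$$
Note that $M+L^2\le2T/L$. Also $S_{M-\kappa}\ge\frac34S_M$, so Proposition 9 gives
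$$S_M\lesssim L^2\Big(R_M+\sum_{j+k\le M}\tilde I_{j,k}(M)\Big).\tag{15}$$

To bound $R_M$, let $w=2^{-M}$. By (12) and a dyadic decomposition, the range $2^{-T/2}<|a|\le w$ contributes $O(2^Lw^{2-2\tau})$ to the expectation in $R_M$.

The variable $a$ has density $O(1/\delta)$, so $\mathbb E|a|^{-4\tau}\lesssim2^{4T/L}$. By Cauchy–Schwarz and (12), the range $|a|\le2^{-T/2}$ contributes $O(2^{2T/L+L/2-T/4})$, which is $O(w^2)$. Hence
$$R_M\lesssim2^Lw^{1/2-\tau}\le2^{L-L^2/4}\le2^{-L}.\tag{16}$$

### Step 3. Upper bounds for the incidences

We claim that, for $j+k\le M$,
$$\tilde I_{j,k}(M)\lesssim A^{-1}+L^{O(1)}2^{-L}+\sum_{M\le t\le j+k+L^2}\big(\tilde e_{t-k,k}+\tilde e_{j,t-j}\big).\tag{17}$$

If $j-k>4L$, then (12) directly gives $\tilde I_{j,k}(M)\lesssim2^{L-(1/2-\tau)(j-k)}\lesssim2^{-L}$.

Now suppose $j-k\le4L$, so that $2^{\tau(j-k)}\le16$. By (4), only pairs with equal parents contribute to $I_{j,k}(T)$. Thus
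$$\tilde I_{j,k}(T)\lesssim2^{T+M/2}/n\lesssim A^{-1}.$$
We sum (8) over $M\le t<T$, in three ranges.

*Range 1: $t>T/2$.* By (11) and $k\le2T/L$,
$$e_{t-k,k}\lesssim\frac{2^{3t/2}}n+2^{k+t/2-2T/3}+2^{L+k-t/2}\lesssim A^{-1}2^{-3(T-t)/2}+2^{-T/7}.$$
By (10), $e_{j,t-j}\lesssim A^{-1}(1+T-t)$. This range therefore contributes $O(A^{-1}+T^{3/2}2^{-T/14})$. That is $O(A^{-1})$, because $A\lesssim T$.

*Range 2: $j+k+L^2<t\le T/2$.* By (13),
$$\sqrt{\tilde e_{t-k,k}\,\tilde e_{j,t-j}}\lesssim(1+t)^{18}\,2^{-(t-j-k)/L}.$$
Since $j+k\le2L^8$, these terms sum to at most $L^{O(1)}2^{-L}$.

*Range 3: $t\le j+k+L^2$.* The arithmetic–geometric mean inequality gives the sum in (17). This proves the claim.

### Step 4. Conclusion

Sum (17) over the $O(L^{16})$ pairs $(j,k)$ with $j+k\le M$. In the last sum of (17), we have $M\le t\le M+L^2$ and $t-L^2\le j+k\le t$. So for fixed $t$ and $k$ there are at most $L^2+1$ values of $j$, and likewise with $j$ and $k$ exchanged. By (14), these sums total
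$$O\big(L^2(S_{M+L^2}-S_{M-1})\big)=O(L^{-3}S_M).$$
Substituting this and (16) into (15) gives
$$S_M\lesssim L^{18}A^{-1}+L^{O(1)}2^{-L}+L^{-1}S_M.$$
Since $S_M\ge1$ and $L\ge L_0$, the last two terms can be absorbed into the left side once $L_0$ is large enough. Hence $1\le S_M\lesssim L^{18}/A$.

Thus $A\lesssim L^{18}$, so $\Theta$ is bounded by an absolute constant. This proves (2), and with it Theorems 3 and 1. ∎

## References

[1] A. Cohen, C. Pohoata, D. Zakharov, *A new upper bound for the Heilbronn triangle problem*, arXiv:2305.18253.

[2] A. Cohen, C. Pohoata, D. Zakharov, *Lower bounds for incidences*, Inventiones Mathematicae (2025).
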